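\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb,paralist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\AI}{A_{\mathrm{I}}}
\newcommand{\AII}{A_{\mathrm{II}}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[2]{\medskip\noindent{\em Step} {#1}: \ {\em #2}.\medskip}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}
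\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Cohomological invariants of Freudenthal triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the early 1990s, M.~Rost attached a Galois cohomology class of degree three to every torsor under a simply connected simple group.
For the split group of type $E_7$, whose torsors are the exceptional Freudenthal triple systems, the invariants of higher degree have remained unknown.
Z.~Reichstein and B.~Youssin asked in 2000 for one of degree seven.

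We determine all cohomological invariants of this group over an algebraically closed base field of characteristic zero.
Above degree three there are exactly three non-zero invariants, and their degrees are $4$, $5$ and $7$.
Two of them are read off from the structurable algebra attached to a vector of the triple system.
We also construct infinitely many triple systems that share all their invariants but have pairwise non-isomorphic automorphism groups.
\end{abstract}

\vspace*{2ex}\noindent
{\tt MSC-2020} : 11E72, 11E81, 12G05, 17A40, 20G41

\noindent
{\tt keywords} : cohomological invariants, Freudenthal triple systems, structurable algebras, Rost invariant, Killing forms, exceptional groups

\section{Introduction}

Around 1990, Jean-Pierre Serre and Markus Rost attached three Galois cohomology classes to every Albert algebra.
Out of this grew the theory of cohomological invariants \cite{GMS}, with its two basic questions: what are all the invariants of a given algebraic group, and do they classify its torsors?
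For the split simply connected groups of type $G_2$, $F_4$ and $E_6$, the first question is answered in \cite{GMS,Ga2}.
The next case is the split simply connected group $G$ of type $E_7$, whose torsors are the exceptional Freudenthal triple systems of dimension $56$.

A first source of information about $G$ is the {\em Rost invariant}, which has degree $3$ and order $12$; see \cite{GP,GHZ} for recent work on it.
Skip Garibaldi \cite{Ga2} showed that there are no further invariants modulo $3$.
The prime $2$ was left open.

A second source is the theory of essential dimension.
Zinovy Reichstein and Boris Youssin \cite{RY} proved that the essential $2$-dimension of $G$ is at least $7$, and asked whether there is a corresponding invariant of degree $7$ modulo $2$.
Their bound has since been recovered from the Rost invariant itself \cite{OR}.
To our knowledge, however, no invariant of $G$ of degree larger than $3$ had been found, apart from products of the Rost invariant with constants.

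Our starting point is a construction of Lien Boelaert and Tom De Medts \cite{BD}, who build on \cite{Fe,Ga1}.
In order to study exceptional Moufang quadrangles, they choose a vector in a Freudenthal triple system and adjoin a square root of its norm.
The triple system then becomes a matrix algebra over a Jordan algebra, and Galois descent produces a {\em structurable algebra}.
This algebra depends on the vector.
We attach three quadratic forms to it, and we determine what remains of them when the vector varies.
This gives invariants of degree $4$ and $5$.
An invariant of degree $7$ comes from the Killing form.

The list is then complete.
Over an algebraically closed base field of characteristic zero, we prove in Theorem~\ref{th:main} that for $n>0$,
\[
\Inv^n(G,\Q/\Z)\cong
\begin{cases}
\Z/12 & \text{if } n=3,\\
\Z/2 & \text{if } n=4,5,7,\\
0 & \text{otherwise.}
\end{cases}
\]
In particular, the question of Reichstein and Youssin about $G$ has a positive answer.
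We do not treat other base fields, nor the adjoint group.

The second basic question has a negative answer for $G$.
The $32$-dimensional structurable algebras in \cite{BD} are determined up to isotopy by a class of degree $3$; see \cite[Remark 7.7]{BD}.
In dimension $56$, all invariants together do not even determine the automorphism group, and extensions of odd degree do not repair this (Theorem~\ref{th:same}).

\subsubsection*{Organization of the paper}

Sections~\ref{se:inv} and~\ref{se:FTS} collect the background on invariants and on triple systems.
In section~\ref{se:detect}, we pass from triple systems to configurations of seven quaternion algebras, and we deduce that two finite abelian subgroups of $G$ detect all invariants.
Section~\ref{se:main} contains the main construction and the classification.
Section~\ref{se:same} is devoted to triple systems with equal invariants.

\subsubsection*{Acknowledgments}

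Several ideas are borrowed.
Defining an invariant by means of a vector and removing the choice by a residue computation is Rost's method for spin groups; it is explained in \cite{Ga2}, as is his invariant of degree $5$ for $\Spin_{12}$.
Extracting Pfister forms from a trace form is Serre's method for $F_4$.
The principle of reducing to abelian subgroups by taking residues goes back to Bogomolov \cite{Bog}.
Our first abelian subgroup is of the kind used in \cite{RY,CS}, and the second is related to the grading found in \cite{AEK}.
Linked quaternion algebras and the sum of their norm forms are studied in \cite{Si,QT}.
The norm obstruction in section~\ref{se:same} is that of \cite{STW}; see \cite{Gi} for its relation to tori and \cite{KLST} for its relation to reduced norms.
Izhboldin \cite{Iz} has an analogous example of non-similar $14$-dimensional quadratic forms with the same Arason invariant.

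\begin{small}
\setcounter{tocdepth}{2}
\renewcommand{\contentsname}{}
\tableofcontents
\end{small}

\section{Cohomological invariants}\label{se:inv}

We fix an algebraically closed field $k$ of characteristic zero, and {\em all fields are assumed to contain $k$}.
A choice of roots of unity in $k$ allows us to omit Tate twists.

\subsection{Galois cohomology and quadratic forms}

We write $H^n(F)=H^n(F,\Z/2)$ and denote cup products by juxtaposition.
We identify $H^1(F)$ with $F^*/F^{*2}$, and $H^2(F)$ with the $2$-torsion of the Brauer group, so that $(a,b)=(a)(b)$ is the class of a quaternion algebra.
Since $-1$ is a square, $(a,a)=0$, and the Witt ring $W(F)$ is an $\FF$-algebra.
We put $\pf{a_1,\dots,a_n}=\qf{1,a_1}\cdots\qf{1,a_n}$.

By the Milnor conjecture \cite{OVV,Vo}, there are isomorphisms $e_n\colon I^n(F)/I^{n+1}(F)\to H^n(F)$, and $H^n(F,\Z/p)$ is the $p$-torsion of $H^n(F,\Q/\Z)$ by the norm residue theorem \cite{Vo}.
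A {\em symbol} is the image under $e_n$ of an $n$-fold Pfister form, and this form is unique.

\begin{theorem}\label{th:pfister}
\begin{compactenum}[\rm (i)]
\item {\rm\cite{Ro}} A class in $H^n(F)$ that becomes a symbol over an extension of odd degree is a symbol.
\item {\rm(Vishik; see \cite{Ka})} A non-zero anisotropic form in $I^n(F)$ of dimension less than $2^n+2^{n-1}$ is similar to an $n$-fold Pfister form.
\end{compactenum}
\end{theorem}

Over $K(\!(t)\!)$, every cohomology class is uniquely of the form $x+(t)y$ and every Witt class is uniquely of the form $\varphi+\qf{t}\psi$, with $x,y,\varphi,\psi$ defined over $K$.
We call $y$ and $\psi$ the {\em residues}.
A Witt class over $K$ lies in $I^n(K)$ as soon as it lies in $I^n(K(\!(t)\!))$.
The residues at the closed points $x$ of the affine line give exact sequences
\begin{gather}
0\to H^n(F)\to H^n(F(t))\to \textstyle\bigoplus_x H^{n-1}(F(x))\to 0, \label{eq:H}\\
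0\to I^n(F)\to I^n(F(t))\to \textstyle\bigoplus_x I^{n-1}(F(x))\to 0, \label{eq:W}
\end{gather}
where $I^n=W$ for $n\le0$; see \cite{GMS,EKM}.

A {\em quaternion class} is an element $R=(a,b)$ of $H^2(F)$, and we put $\rho_R=\qf{a,b,ab}$.
We use the following standard facts freely; see \cite{Lam,KMRT}.
\begin{compactitem}
\item The map $R\mapsto\rho_R$ is a bijection onto the isometry classes of ternary forms of square determinant. The field $F(\sqrt c)$ splits $R$ if and only if $\rho_R$ represents $c$. Any class split by $F(\sqrt c)$ has the form $(c,c')$.
\item (Albert) The sum $R+R'$ of two quaternion classes is a quaternion class if and only if $\rho_R\perp\rho_{R'}$ is isotropic, if and only if some $F(\sqrt c)$ splits both.
\item (Common slot lemma) If $(a,x)=(b,y)$, then both are equal to $(a,c)=(b,c)$ for some $c$.
\item Let $B\in H^2(K)$ and $a\in K^*$, and suppose that $B+(t,a)$ is a quaternion class over $K(\!(t)\!)$. If $a$ is a square, then $B$ is a quaternion class. If not, then $K(\sqrt a)$ splits $B$.
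\end{compactitem}

\subsection{Invariants}

\begin{definition}
Let $\mathcal F$ be a functor from fields to sets.
An {\em invariant} of degree $n$ of $\mathcal F$ is a natural transformation $\alpha\colon\mathcal F\to H^n$.
It is {\em unramified} if $\alpha(\xi)$ has residue zero for all $K$ and all $\xi\in\mathcal F(K(\!(t)\!))$.
For an algebraic group $\Gamma$ over $k$, we write $\Inv^n(\Gamma)$ for the group of invariants of degree $n$ of $H^1(-,\Gamma)$.
Replacing $H^n$ by $H^n(-,\Q/\Z)$ or by $W$ defines $\Inv^n(\Gamma,\Q/\Z)$ and the {\em Witt invariants}.
\end{definition}

\begin{definition}
Suppose that the elements of $\mathcal F(F)$ are tuples of classes in $H^1(F)$ and $H^2(F)$.
We call $\mathcal F$ {\em parametrized} if there is a dense open subset $\Omega$ of an affine space over $k$ with the following property.
There is a tuple of sums of symbols, whose entries are invertible functions on $\Omega$, such that evaluation defines a surjection $\Omega(F)\to\mathcal F(F)$ for every $F$.
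\end{definition}

\begin{lemma}\label{le:param}
An unramified invariant $\alpha$ of a parametrized functor is zero as soon as it vanishes on the zero tuple.
\end{lemma}
\begin{proof}
Join a point of $\Omega(k)$ to a given point of $\Omega(F)$ by a line, with these points at $t=0$ and $t=1$.
We obtain $\xi_0,\xi_1\in\mathcal F(F)$ and $\xi\in\mathcal F(F(t))$, where $\xi_0$ is the zero tuple.
By \eqref{eq:H}, $\alpha(\xi)\in H^n(F)$.
Over $F(\!(t-i)\!)$ we have $\xi=\xi_i$, because a unit is equal to its value up to a square.
Hence $\alpha(\xi_1)=\alpha(\xi)=\alpha(\xi_0)=0$.
\end{proof}

Let $A$ be a finite abelian $2$-group.
Each $\chi\in\Hom(A,\Z/2)$ assigns a square class to every $A$-torsor, and we denote this class by $\chi$ as well.
The invariants of $A$ form the exterior algebra on $\Hom(A,\Z/2)$.
Over a base field $F$ instead of $k$, they form the free $H^*(F)$-module on the same basis; see \cite{GMS,Ga2}.

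Now let $M=\bigoplus M_\chi$ be an orthogonal representation of $A$ over $k$.
If $2\chi\ne0$, then every twist of $M_\chi\oplus M_{-\chi}$ is hyperbolic.
So the twist of $M$ by an $A$-torsor has Witt class
\begin{equation}\label{eq:twist}
\sum_{\chi\in\Hom(A,\Z/2)}(\dim M_\chi)\,\qf{\chi}.
\end{equation}

\section{Freudenthal triple systems and groups of type $E_7$}\label{se:FTS}

\subsection{Freudenthal triple systems}

Let $J$ be an Albert algebra over $F$, with norm $N$, trace form $T$ and adjoint $\sharp$.
The space $M(J)$ of matrices $\left(\begin{smallmatrix}x_1&y_1\\y_2&x_2\end{smallmatrix}\right)$ with $x_i\in F$ and $y_i\in J$ carries the symplectic form $x_1x_2'-x_2x_1'+T(y_1,y_2')-T(y_2,y_1')$ and the quartic {\em norm}
\[ \nu=4x_1N(y_1)+4x_2N(y_2)-4T(y_1^\sharp,y_2^\sharp)+\bigl(T(y_1,y_2)-x_1x_2\bigr)^2 . \]
Let $\VV$ be this structure for the Albert algebra over $k$.
Then $G=\Aut(\VV)$ is simply connected of type $E_7$, and $H^1(F,G)$ classifies the forms of $\VV$ over $F$ \cite{Ga1}.
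We call these forms {\em triple systems}, and those isomorphic to some $M(J)$ are {\em reduced}.
We write $\g$ for the Lie algebra of the automorphism group of the triple system under consideration.

\begin{theorem}[{\cite{Fe}; see \cite[Construction 5.3]{BD}}]\label{th:reduce}
If a triple system contains a vector whose norm is a non-zero square, then it is reduced.
\end{theorem}

Put $v_s=\left(\begin{smallmatrix}s&1\\0&0\end{smallmatrix}\right)$, so that $\nu(v_s)=4s$.
These vectors are fixed by the automorphism group $F_4$ of the Albert algebra.

\begin{theorem}[\cite{Ha}]\label{th:orbits}
The group $G\times\Gm$ is transitive on $\{\nu\ne0\}\subset\VV$, and the stabilizers in $G$ of these vectors are simple of type $E_6$.
The $G$-orbit of $v_0$ is dense in $\{\nu=0\}$, and the stabilizer of $v_0$ is the semidirect product of $F_4$ with a unipotent normal subgroup.
\end{theorem}

Let $h\colon\Gm\to G$ act on $(x_1,y_1,y_2,x_2)$ with weights $(-3,1,-1,3)$.
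It commutes with $F_4$ and induces the usual grading $\g=\g_{-2}\oplus\g_0\oplus\g_2$.
Here $\g_0$ is the sum of the Lie algebra of $h$ and the Lie algebra of the isometry group of $N$.

The center of $G$ is generated by $z=h(-1)$, which acts as $-1$.
Twisting a triple system $V$ by $\lambda\in F^*/F^{*2}=H^1(F,\qf z)$ gives the triple system $V_\lambda=\sqrt\lambda\,V$, with $\nu(\sqrt\lambda\,v)=\lambda^2\nu(v)$.
Since $G$ has no outer automorphisms, $\Aut(V')\cong\Aut(V)$ if and only if $V'\cong V_\lambda$ for some $\lambda$.
Moreover $M(J)_\lambda\cong M(J)$, because $z$ lies in the split torus $h(\Gm)$ of $\Aut(M(J))$.

\subsection{The Rost invariant}

\begin{theorem}[{see \cite{GMS,KMRT,Ga2}}]\label{th:known}
\begin{compactenum}[\rm (i)]
\item The group $\Inv^n(G,\Q/\Z)$ is zero for $n=1,2$. For $n=3$ it is cyclic of order $12$, generated by the Rost invariant $r$. For $n\ge4$, $G$ has no non-zero invariants with values in $H^n(-,\Z/3)$.
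\item To every Albert algebra $J$ are attached a $3$-fold and a $5$-fold Pfister form $q_3(J)$ and $q_5(J)$. The trace form on the space $J_0$ of elements of trace zero has Witt class $q_3(J)+q_5(J)$.
\item The $2$-primary component $r_2$ of $r$ satisfies $r_2(M(J))=e_3(q_3(J))$.
\end{compactenum}
\end{theorem}

By (iii), the form $q_3(J)$ depends only on the reduced triple system $V=M(J)$.
We denote it by $n(V)$.

\subsection{Three subgroups}\label{ss:sub}

Let $E=\FF^3$, and view its non-zero vectors $p$ as the points of the Fano plane.
The group $G$ has a unique conjugacy class of subsystem subgroups of type $7A_1$; let $H$ be one of them.
Its factors $\SL_2$ can be indexed by the points in such a way that $\VV$ is the sum, over the seven lines, of the tensor products of the three corresponding standard representations \cite{Ma}.
Therefore
\[ H=\SL_2^7/C,\qquad C=\bigl\{((-1)^{\ell(p)})_p\mid \ell\in E^*\bigr\}. \]
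The center $Z=\mu_2^7/C$ of $H$ has order $16$, it contains $z=(-1,\dots,-1)$, and its fixed space in $\g$ is the Lie algebra of $H$.

Let $X=\left(\begin{smallmatrix}i&0\\0&-i\end{smallmatrix}\right)$ and $Y=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, where $i^2=-1$.
Their images generate a Klein four-group in $\PGL_2$.
A torsor under this four-group induces the quaternion class given by the product of any two distinct non-trivial characters.

\paragraph{The group $\AI$}
Let $\AI\subset H$ be generated by $Z$, the elements $(X^{\ell(p)})_p$ with $\ell\in E^*$, and $\iota=(Y,\dots,Y)$.
The generators other than $\iota$ generate the $2$-torsion $S[2]$ of the diagonal maximal torus $S$.
The element $\iota$ inverts $S$, and $\iota^2=z$.
Hence $\AI\cong(\Z/2)^6\times\Z/4$, and
\[ \Hom(\AI,\Z/2)=\FF\,d\oplus U, \]
where $d$ has kernel $S[2]$ and $U$ consists of the characters vanishing on $\iota$.

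The space $U$ is the root lattice modulo twice the weight lattice.
It is a symplectic space of dimension $6$.
Its non-zero vectors correspond to the $63$ pairs of opposite roots, and the Weyl group induces $\Sp(U)$ on it \cite[Ch.~VI, \S4, Exercises]{Bou}.
We fix a symplectic basis $u_1,u_1',u_2,u_2',u_3,u_3'$.
Let $\omega_j\in\Lambda^{2j}U$ be the $j$-th elementary symmetric function of $u_1u_1'$, $u_2u_2'$, $u_3u_3'$.

\paragraph{The group $\AII$}
For each point $p$, identify $E/\qf p$ with the four-group in the $p$-th factor of $H/Z=\PGL_2^7$.
This embeds $E$ in $H/Z$; let $\AII$ be its preimage in $H$.
The commutator of lifts of $x,y\in E$ is $((-1)^{\det(x,y,p)})_p\in C$, so $\AII$ is abelian.

The square of a lift of $x\neq0$ has entry $-1$ at the six points $p\ne x$.
These squares generate the subgroup of $Z$ given by an even number of signs, which is a complement to $\qf z$.
Hence $\AII\cong(\Z/4)^3\times\qf z$.
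A basis of $\Hom(\AII,\Z/2)$ consists of the coordinates $\chi_1,\chi_2,\chi_3$ of $E$ and a character $\chi_0$ with $\chi_0(z)\neq0$.

\section{Triple systems and linked quaternion algebras}\label{se:detect}

The aim of this section is the following result.

\begin{theorem}\label{th:detect}
An invariant of $G$ or of $H$ is zero if its restrictions to $\AI$ and $\AII$ are zero.
\end{theorem}

\subsection{Linked systems}

\begin{lemma}\label{le:H}
Every $G$-torsor reduces to $H$ over an extension of odd degree.
\end{lemma}
\begin{proof}
Let $V$ be a triple system, and choose a maximal torus of $\Aut(V)$.
There are $63$ pairs of opposite roots, so after an extension of odd degree one pair is Galois stable.
It defines a subgroup of type $A_1$, with centralizer $D$ of type $D_6$.
The fixed space of the first subgroup in $V$ is a half-spin representation of $D$ defined over the ground field.
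Thus $D$ is the spin group of an algebra of degree $12$ with an orthogonal involution of trivial discriminant and trivial Clifford invariant.

By \cite[Theorem 3.2]{QT}, such an algebra with involution is an orthogonal sum of three algebras of degree $4$ with involutions of trivial discriminant.
So $\Aut(V)$ has a subsystem subgroup of type $7A_1$ all of whose factors are defined over the ground field.
The simultaneous normalizer in $G$ of the seven factors of $H$ is $H$ itself, since $\SL_2$ has only inner automorphisms and $H$ has maximal rank.
Therefore the torsor reduces to $H$.
\end{proof}

\begin{definition}
A {\em linked system} over $F$ is a homomorphism $Q\colon E\to H^2(F)$ all of whose values are quaternion classes.
It is
\begin{compactitem}
\item of {\em type I} if $Q(p)=(d,a(p))$ for some $d\in F^*$ and some homomorphism $a\colon E\to H^1(F)$;
\item of {\em type II} if its values on some basis of $E$ are $(b,c)$, $(c,a)$, $(a,b)$ for some $a,b,c\in F^*$.
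\end{compactitem}
\end{definition}

An $H$-torsor induces seven quaternion algebras through $H\to\PGL_2^7$.
The characters of $Z$ correspond to the sets of points with sum zero.
So the cohomology sequence of $Z\to H\to\PGL_2^7$ gives a bijection
\begin{equation}\label{eq:orbits}
H^1(F,H)/H^1(F,Z)\longrightarrow\{\text{linked systems over }F\}.
\end{equation}
The systems of type I and II are precisely those induced from $\AI/Z$ and $\AII/Z$.
(In the second case, $Q(p)$ is the contraction of $\chi_1\chi_2\chi_3$ with $p$; this shows that the choice of basis is irrelevant.)
Every $H$-torsor above such a system therefore reduces to $\AI$ or to $\AII$.

\begin{lemma}\label{le:Lparam}
The functor of linked systems is parametrized.
\end{lemma}
\begin{proof}
As parameters we take $a,b\in F$, vectors $w_1,\dots,w_4\in F^3$ and $y_1,y_2,y_3\in F$.
Put
\begin{gather*}
R=(a,b),\qquad c_i=\rho_R(w_i)\quad(i=1,2,3),\qquad c=c_1c_2c_3,\\
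s=(y_1^2+cy_2^2)\bigl(\rho_R(w_4)+cy_3^2\bigr),
\end{gather*}
and require that $abcs\ne0$.
Let $Q$ take the values $Q_i=R+(c_i,s)$ on the standard basis.
Then $Q_i$ is split by $F(\sqrt{c_i})$, and $Q_i+Q_j=(c_ic_j,s)$.
The last value is $R+(c,s)$.
For an arbitrary $s\in F^*$, this is a quaternion class if and only if $\rho_R\perp\qf{c}\perp s\qf{1,c}$ is isotropic.
That happens if and only if $\rho_R\perp\qf c$ and $s\qf{1,c}$ represent a common non-zero value, that is, if and only if $s$ has the displayed shape.
In particular, $Q$ is a linked system.

Conversely, let $Q$ be a linked system with values $Q_1,Q_2,Q_3$ on the standard basis.
By the previous paragraph, it suffices to write $Q_i=R+(c_i,s)$, where $R$ is a quaternion class and $\rho_R$ represents each $c_i$.
Let $\{i,j,l\}=\{1,2,3\}$.
By Albert's theorem, there is a $b_i\in F^*$ represented by both $\rho_{Q_j}$ and $\rho_{Q_l}$.
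Choose two vectors on which $\rho_{Q_i}$ takes the values $b_j$ and $b_l$, and let $g_i$ be their inner product.
The rational points of these affine quadrics are dense, so $g_i$ can take infinitely many values.

Let $\varphi$ be the ternary form whose matrix has diagonal $b_1,b_2,b_3$ and entry $g_i$ in position $(j,l)$.
We may assume that $s=\det\varphi$ and the minors $c_i=b_jb_l-g_i^2$ are non-zero.
Then $\rho_{Q_i}\cong\qf{b_j,b_jc_i,c_i}$, so $Q_i=(b_j,c_i)$.
Also $s\varphi\cong\qf{sb_j,sb_jc_i,c_i}$.
Hence the class $R$ with $\rho_R\cong s\varphi$ equals $Q_i+(s,c_i)$ for each $i$, and $\rho_R$ represents $c_i$.
\end{proof}

\subsection{Ramified linked systems}

A ramified linked system will turn out to be described by the following data over the residue field.

\begin{definition}
For $m=3,4$, let $\Sm_m(F)$ be the set of tuples $(a_1,\dots,a_m;R)$, where the $a_i$ are square classes with product $1$ and $R\in H^2(F)$ is split by each $F(\sqrt{a_i})$.
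For $m=3$, we call the tuple {\em special} if $R=0$ or $R=(a_1,a_2)$.
For $m=4$, we call it {\em special} if there is a $c\in F^*$ with $R=(c,a_i)$ for all $i$.
Both conditions are symmetric in the $a_i$.
\end{definition}

\begin{lemma}\label{le:S}
An invariant of $\Sm_m$ that vanishes on all special tuples is zero.
\end{lemma}
\begin{proof}
We verify the hypotheses of Lemma~\ref{le:param}.
To see that the invariant is unramified, we show that a tuple over $K(\!(t)\!)$ that does not come from $K$ is special.
We may assume that $R\neq0$.
Let $b\in K^*/K^{*2}$ be the residue of $R$.
If $a_i$ has odd valuation, then $R=(a_i,b)$, because $\sqrt{a_i}$ splits $R$.
In particular $b\ne1$; this also holds if all $a_i$ have even valuation, since the tuple does not come from $K$.
If $a_i$ has even valuation, then adjoining $\sqrt{a_i}$ must kill the residue, so $a_i=b$.

The number of $a_i$ of odd valuation is even.
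If it is $0$, then all $a_i$ equal $b$, so $m=4$ and the tuple is special.
If it is $4$, we take $c=b$.
If it is $2$, then up to order the tuple is $(a,ab,b;(a,b))$ or $(a,a,b,b;(a,b))$.
Both are special, the latter with $c=ab$.

Next we parametrize $\Sm_3$.
Take a binary form $\varphi$ with matrix $\left(\begin{smallmatrix}b_1&g\\g&b_2\end{smallmatrix}\right)$ and determinant $D$, a vector $x\in F^2$ and $y\in F$.
Put $c=(b_1b_2-Dy^2)/\varphi(x)$, and require that $b_1,b_2,D,\varphi(x),c$ are non-zero.
For $R=(cb_1,D)$, the form $\rho_R\cong c\varphi\perp\qf D$ represents $cb_1$, $cb_2$ and $b_1b_2$.
So $(cb_1,cb_2,b_1b_2;R)\in\Sm_3(F)$.

Every tuple arises in this way with $c=1$.
Indeed, choose vectors $w_1,w_2,w_3$ in general position on which $\rho_R$ takes the values $a_1,a_2,a_1a_2$.
Let $\varphi$ be the Gram matrix of $w_1,w_2$.
Their orthogonal complement is isometric to $\qf D$, and we let $(x,y)$ be the coordinates of $w_3$.

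Finally we parametrize $\Sm_4$.
Take a ternary form $\varphi$ with matrix $(b_{ij})$ and a vector $x\in F^3$ with $x_1x_2\neq0$ and $\varphi(x)=b_{11}b_{22}b_{33}$.
This equation expresses $b_{12}$ in terms of the other parameters, which are free.
Require that the $b_{ii}$, $s=\det\varphi$ and $D=b_{11}b_{22}-b_{12}^2$ are non-zero.
For $R=(sb_{11},D)$ we have $\rho_R\cong s\varphi$, so $(sb_{11},sb_{22},sb_{33},s\varphi(x);R)\in\Sm_4(F)$.

To obtain a given tuple, choose vectors $w_1,\dots,w_4$ in general position on which $\rho_R$ takes the values $a_1,a_2,a_3,a_1a_2a_3$.
Let $\varphi$ be the Gram matrix of $w_1,w_2,w_3$, and let $x$ be the coordinate vector of $w_4$.
Then $s$ is a square, and we recover the tuple.
\end{proof}

\begin{lemma}\label{le:L}
An invariant $\alpha$ of linked systems that vanishes on the systems of type~I and~II is zero.
\end{lemma}
\begin{proof}
By Lemmas~\ref{le:param} and~\ref{le:Lparam}, we only have to show that $\alpha$ is unramified.
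Write a linked system over $K(\!(t)\!)$ as $Q(p)=B(p)+(t,a(p))$, with homomorphisms $B\colon E\to H^2(K)$ and $a\colon E\to H^1(K)$.
Whenever $a(p)\neq1$, the class $B(p)$ is split by $\sqrt{a(p)}$.

If $a$ is trivial, then $Q$ comes from $K$, and the residue is zero.
If $a$ has rank $1$, then the points with $a(p)\ne1$ generate $E$, and one square root splits all $Q(p)$.
So $Q$ is of type I.

Suppose that $a$ has rank $2$ or $3$, and put $m=\operatorname{rank}(a)+1$.
Choose $0\ne\ell\in E^*$ such that $a$ is injective on $\ker\ell$.
The values of $B$ at the three points of $\ker\ell$ give a relation $(a',x)+(a'',y)=(a'a'',w)$, so $(a',xw)=(a'',yw)$.
By the common slot lemma, there is an $s\in K^*$ with $(a',x)=(a',s)$ and $(a'',y)=(a'',s)$.
After replacing $t$ by $st$, the map $B$ vanishes on $\ker\ell$, and therefore
\begin{equation}\label{eq:loop}
Q(p)=\ell(p)R+(t,a(p))
\end{equation}
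for some $R\in H^2(K)$.
Let $p_1,\dots,p_4$ be the points with $\ell(p_i)=1$, numbered so that $a(p_4)=1$ if $m=3$.
Then $(a(p_1),\dots,a(p_m);R)\in\Sm_m(K)$.

Conversely, take any $(a_1,\dots,a_m;R)\in\Sm_m(F)$, and put $a_4=1$ if $m=3$.
Then $a(p_i)=a_i$ defines a homomorphism, and \eqref{eq:loop} is a linked system over $F(\!(t)\!)$.
The two components of its image under $\alpha$ in $H^n(F)\oplus(t)H^{n-1}(F)$ are invariants of $\Sm_m$.

These two invariants vanish on special tuples.
Indeed, if $m=4$, then $Q(p)=(ct,a(p))$ is of type I.
If $m=3$ and $R=0$, then $Q$ is of type I as well.
If $m=3$ and $R=(a_1,a_2)$, then $Q$ takes the values $(a_1,a_2)$, $(t,a_1)$, $(t,a_2)$ on the basis $p_4$, $p_1+p_4$, $p_2+p_4$, so it is of type II.
By Lemma~\ref{le:S}, $\alpha$ vanishes on all systems \eqref{eq:loop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:detect}]
Restriction to an extension of odd degree is injective on $H^n$.
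By Lemma~\ref{le:H}, it is thus enough to treat $\alpha\in\Inv^n(H)$.
We use induction on $n$, there being nothing to prove in negative degree.

Identify $Z$ with $\mu_2^4$, and fix an $H$-torsor $\xi$ over $F$.
The map $\lambda\mapsto\alpha(\lambda\cdot\xi)$ is an invariant of $Z$ over the base field $F$, so
\[ \alpha(\lambda\cdot\xi)=\alpha(\xi)+\sum_{\emptyset\neq I\subseteq\{1,2,3,4\}}\alpha_I(\xi)\prod_{i\in I}(\lambda_i) \]
with unique coefficients $\alpha_I(\xi)$.
Each $\alpha_I$ is an invariant of $H$ of degree $n-|I|$.
It vanishes on $\AI$ and $\AII$, because these groups contain $Z$.
By induction $\alpha_I=0$.
So $\alpha$ factors through \eqref{eq:orbits}, and Lemma~\ref{le:L} applies.
\end{proof}

\begin{corollary}\label{co:witt}
If a Witt invariant $\varphi$ of $G$ or of $H$ takes values in $I^n$ on $\AI$ and on $\AII$, then all its values lie in $I^n$.
If it vanishes on these two groups, then it is zero.
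\end{corollary}
\begin{proof}
Suppose that $\varphi$ takes values in $I^m$ with $m<n$.
Theorem~\ref{th:detect} gives $e_m\circ\varphi=0$, so $\varphi$ takes values in $I^{m+1}$.
The last assertion follows from $\bigcap_nI^n(F)=0$.
\end{proof}

\section{The invariants of arbitrary triple systems}\label{se:main}

\begin{theorem}\label{th:main}
Let $G$ be the simply connected group of type $E_7$ over an algebraically closed field of characteristic zero.
\begin{compactenum}[\rm (i)]
\item For $n>0$, the group $\Inv^n(G)$ is zero unless $n\in\{3,4,5,7\}$. In these four degrees it has exactly one non-zero element $f_n$, with the following restrictions:
\[
\begin{array}{c|cccc}
&f_3&f_4&f_5&f_7\\ \hline
\AI&0&0&d\,\omega_2&d\,\omega_3\\
\AII&\chi_1\chi_2\chi_3&\chi_0\chi_1\chi_2\chi_3&0&0
\end{array}
\]
\item We have $f_3=6r$, and $\Inv^n(G,\Q/\Z)=\Inv^n(G)$ for all $n\geq4$.
\item The values of $f_3$, $f_4$ and $f_7$ are symbols. If $\pi_3$ and $\pi_7$ are the Pfister forms corresponding to $f_3(V)$ and $f_7(V)$, then the Killing form of $\Aut(V)$ has Witt class $\qf1+\pi_3+\pi_7$.
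\end{compactenum}
\end{theorem}

The theorem will be assembled at the end of this section from Lemma~\ref{le:bound} and Theorems~\ref{th:killing} and~\ref{th:45}.

\subsection{An upper bound}

\begin{lemma}\label{le:bound}
The restriction to $\AI$ of an invariant of $G$ of positive degree lies in the span of $d$, $d\omega_1$, $d\omega_2$, $d\omega_3$.
Consequently, $\Inv^n(G)$ has order at most $2$ for $n=4,5,7$, and it is zero for $n=6$ and for $n\ge8$.
\end{lemma}
\begin{proof}
Write the restriction as $\beta_0+d\beta$ with $\beta_0,\beta\in\Lambda U$.
All $S$-torsors are trivial, so restricting further to $S[2]$ gives $\beta_0=0$.

Every element of the Weyl group has a lift that commutes with $\iota$.
Indeed, any lift conjugates $\iota$ into $\iota S$, and all elements of $\iota S$ are conjugate under $S$.
Such lifts normalize $\AI$, fix $d$, and induce $\Sp(U)$ on $U$.
Hence $\beta$ is fixed by $\Sp(U)$.
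Invariance under the transvections along $u_i$ and $u_i'$ shows that a monomial of $\beta$ contains $u_i$ if and only if it contains $u_i'$.
Permuting the three hyperbolic planes then shows that $\beta$ lies in the span of $1,\omega_1,\omega_2,\omega_3$.

The only non-zero invariant of $\AII$ of degree at least $4$ is $\chi_0\chi_1\chi_2\chi_3$.
The second assertion now follows from Theorem~\ref{th:detect}.
\end{proof}

\subsection{The Killing form}

Let $\theta(V)\in W(F)$ be the sum of $\qf1$ and the Killing form of $\g$.

\begin{theorem}\label{th:killing}
We have $\theta(V)\in I^3(F)$, and $f_3:=e_3\circ\theta$ is equal to $6r$.
The class $f_3(V)$ is a symbol, and the corresponding Pfister form $\pi_3(V)$ satisfies $\theta(V)+\pi_3(V)\in I^7(F)$.
The invariants $f_3$ and $f_7:=e_7\circ(\theta+\pi_3)$ have the restrictions listed in Theorem~\textup{\ref{th:main}}.
\end{theorem}
\begin{proof}
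The group $\AI$ acts on the $7$-dimensional Lie algebra of $S$ through $d$.
If the roots $\pm\alpha$ correspond to $u\in U$, then it acts on the sum of their root spaces through $u$ and $u+d$.
By \eqref{eq:twist}, on $\AI$ we get
\[ \theta=\pf d\sum_{u\in U}\qf u=\pf{d,u_1,u_1',u_2,u_2',u_3,u_3'} . \]

For $\AII$, only the fixed space of $Z$ in $\g$ contributes to \eqref{eq:twist}, since $Z$ is generated by $z$ and by squares.
The $p$-th summand $\mathfrak{sl}_2$ affords the three non-zero characters of $E$ that vanish at $p$.
So each non-zero character of $E$ occurs three times, and $\theta=\pf{\chi_1,\chi_2,\chi_3}$ on $\AII$.

By Corollary~\ref{co:witt}, $\theta$ takes values in $I^3$.
The invariant $f_3$ is non-zero of order $2$, so it equals $6r$.

To prove that $f_3(V)$ is a symbol, we may assume by Lemma~\ref{le:H} and Theorem~\ref{th:pfister}(i) that $V$ comes from an $H$-torsor.
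Let $Q$ be its linked system, and let $n_p$ be the norm form of $Q(p)$.
The Witt invariant $\sum_pn_p$ of $H$ is a $4$-fold Pfister form on $\AI$, and it is $\pf{\chi_1,\chi_2,\chi_3}$ on $\AII$.
By Corollary~\ref{co:witt}, it is congruent to $\theta$ modulo $I^4$.

Fix a point $p_0$.
Then $\sum_pn_p$ is the sum, over the three lines through $p_0$, of the sum of the three norm forms on each line.
By Albert's theorem, the classes on such a line are $Q(p_0)=(x,y)$, $(x,y')$ and $(x,yy')$ for some $x,y,y'$.
Their norm forms add up to $\pf{x,y,y'}$, whose image under $e_3$ is $Q(p_0)\,(y')$.
Adding up over the three lines gives $f_3(V)=Q(p_0)\,(c)$ for some $c\in F^*$, which is a symbol.

Hence $\pi_3$ is a Witt invariant of $G$.
The sum $\theta+\pi_3$ is zero on $\AII$, and on $\AI$ it is the $7$-fold Pfister form displayed above.
Corollary~\ref{co:witt} completes the proof.
\end{proof}

\subsection{The main construction}

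For degrees $4$ and $5$ we use the structurable algebra of \cite[Construction 5.3]{BD}.
We need only three of its ingredients: the quadratic algebra generated by its skew elements, the Albert algebra that appears over this quadratic algebra, and its derivation algebra.
We define these directly in terms of the chosen vector.

\begin{construction}\label{con:main}
Let $V$ be a triple system over $F$.

\step{1}{The quadratic forms attached to a vector}

\noindent
Let $v\in V$ with $\nu(v)\ne0$, and let $\Delta=F[\delta]/(\delta^2-\nu(v))$.
By Theorem~\ref{th:reduce}, $V_\Delta$ is reduced, so we have the $3$-fold Pfister form $n=n(V_\Delta)$ over the \'etale algebra $\Delta$.
Using the transfer along the trace of $\Delta/F$, we put
\[ \sigma(v)=\Tr_*\bigl(\qf\delta\,n\bigr),\qquad \tau(v)=\Tr_*(n). \]
Let $\g_v$ be the annihilator of $v$ in $\g$.
It is simple of type $E_6$ by Theorem~\ref{th:orbits}, so the Killing form of $\g$ restricts to a non-degenerate form $\kappa(v)$ on $\g_v$.

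These three Witt classes are compatible with isomorphisms and field extensions.
They do not change when $v$ is multiplied by a scalar, since $\delta$ is then multiplied by a square.

\step{2}{Residues}

\noindent
Suppose that $V$ is defined over $K$, and let $v\in V\otimes K[[t]]$ have reduction $\bar v$.
If $\nu(\bar v)\ne0$, then Theorem~\ref{th:orbits} and Hensel's lemma give $v=c\,g\bar v$ for a unit $c$ and an automorphism $g$ over $K[[t]]$.
Hence
\begin{equation}\label{eq:good}
\sigma(v)=\sigma(\bar v),\quad\tau(v)=\tau(\bar v),\quad\kappa(v)=\kappa(\bar v)\qquad\text{in }W(K(\!(t)\!)).
\end{equation}

Now suppose that $\nu(v)$ is a uniformizer, and that $\bar v$ lies in the dense orbit of $\{\nu=0\}$.
We claim that
\begin{equation}\label{eq:bad}
\sigma(v)=0,\quad\text{and the residue of }\kappa(v)+\tau(v)\text{ lies in }I^5(K).
\end{equation}

The pair $(V,\bar v)$ is a twist of $(\VV,v_0)$ by a torsor under the stabilizer of $v_0$.
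This torsor reduces to $F_4$ by Theorem~\ref{th:orbits}.
So we may assume that $(V,\bar v)=(M(J),v_0)$ for an Albert algebra $J$ over $K$.
The map $(g,s)\mapsto gv_s$ from $\Aut(V)\times\mathbb A^1$ to $V$ is smooth at $(1,0)$, because the orbit of $v_0$ has codimension one and $\nu(v_s)=4s$.
By Hensel's lemma we may further assume that $v=v_s$, where $s$ is a uniformizer.

Now $n$ is the extension of $q_3(J)$ to $\Delta$.
Since $\Tr_*\qf\delta$ is hyperbolic and $\Tr_*\qf1=\pf s$, the projection formula gives
\[ \sigma(v)=0,\qquad \tau(v)=\pf s\,q_3(J). \]

It remains to compute $\kappa(v_s)$.
We have $h(i)v_1=iv_1$, so $h(i)$ preserves $\g_{v_1}$ and splits it orthogonally as $(\g_{v_1}\cap\g_0)\oplus\mathfrak m$ with $\mathfrak m\subset\g_{-2}\oplus\g_2$.
The first summand is $\Der(J)$.
The second has dimension $78-52=26$, and $\Der(J)$ acts non-trivially on it because $\g_{v_1}$ is simple.
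For the Albert algebra over $k$, there is therefore an $F_4$-equivariant isomorphism $\mathfrak m\cong J_0$, which by Schur's lemma can be scaled to an isometry.
Twisting gives such an isometry for every $J$.

Let $\epsilon^4=s$.
Then $h(\epsilon)v_s=\epsilon v_1$, so $h(\epsilon)^{-1}$ carries $\g_{v_1}$ to $\g_{v_s}$.
It is the identity on $\Der(J)$.
On $\mathfrak m$, the map $\epsilon^2h(\epsilon)^{-1}$ sends $x_{-2}+x_2$ to $sx_{-2}+x_2$; it is defined over $K(\!(t)\!)$ and multiplies the Killing form by $s$.
By Theorem~\ref{th:known}(ii), we conclude that
\[ \kappa(v)\in W(K)+\qf s\bigl(q_3(J)+q_5(J)\bigr). \]
The residue of $\kappa(v)+\tau(v)$ with respect to $s$ is therefore $q_5(J)$.
Changing the uniformizer only scales the residue, so \eqref{eq:bad} is proved.

\step{3}{Removing the choice of the vector}

\noindent
Call a line in $V$ {\em good} if the restriction of $\nu$ to it has only simple zeros, all lying in the dense orbit of $\{\nu=0\}$.
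If $\nu(v)\neq0$, then a general line through $v$ is good.
Indeed, the projection of the reduced hypersurface $\{\nu=0\}$ from $v$ is quasi-finite, hence generically \'etale, and the complement of the dense orbit has smaller dimension.
So any two vectors of non-zero norm can be joined by good lines over $F$ to a common third vector of non-zero norm.

Let $v(t)$ be the generic point of a good line.
By \eqref{eq:good} and \eqref{eq:bad}, all residues of $\sigma(v(t))$ vanish, and all residues of $\kappa(v(t))+\tau(v(t))$ lie in $I^5$.
The sequence \eqref{eq:W}, for $n=0$ and $n=6$, gives
\[ \sigma(v(t))\in W(F),\qquad\kappa(v(t))+\tau(v(t))\in W(F)+I^6(F(t)). \]
We now apply \eqref{eq:good} at the rational points of the line where $\nu\neq0$.
It follows that
\[ \sigma(V):=\sigma(v)\in W(F)\qquad\text{and}\qquad\phi(V):=\kappa(v)+\tau(v)\in W(F)/I^6(F) \]
do not depend on $v$.

\hfill{\tt [End of Construction~\ref{con:main}]}
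\end{construction}

\begin{theorem}\label{th:45}
\begin{compactenum}[\rm (i)]
\item We have $\sigma(V)+\pi_3(V)\in I^4(F)$, and $f_4:=e_4\circ(\sigma+\pi_3)$ satisfies $f_4(V_\lambda)=f_4(V)+(\lambda)f_3(V)$. In particular, $f_4\ne0$.
\item There is a constant $\varepsilon\in\{0,1\}$ such that $\phi(V)+\varepsilon\pi_3(V)\in I^5(F)/I^6(F)$ for all $V$. The invariant $f_5:=e_5\circ(\phi+\varepsilon\pi_3)$ restricts to $d\omega_2$ on $\AI$.
\end{compactenum}
\end{theorem}
\begin{proof}
Replacing $(V,v)$ by $(V_\lambda,\sqrt\lambda\,v)$ multiplies $\delta$ by $\lambda$, and leaves $\Delta$, $n$, $\g$ and $\g_v$ unchanged.
Hence
\begin{equation}\label{eq:scale}
\sigma(V_\lambda)=\qf\lambda\sigma(V),\qquad\phi(V_\lambda)=\phi(V),\qquad\pi_3(V_\lambda)=\pi_3(V).
\end{equation}
The transfer preserves $I^3$ and induces the corestriction on $H^3$ \cite{EKM}.
Since $e_3(n)=r_2(V)_\Delta$, we get $e_3(\sigma(V))=2r_2(V)=f_3(V)$.
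Together with \eqref{eq:scale}, this proves (i).

We now compute $\phi$ on $\AI$.
Let $w\in\VV$ be a weight vector for $S$, of weight $\varpi$, and put $w_\pm=w\pm i\,\iota w$.
The pair of weight spaces for $\pm\varpi$ is conjugate under $G$ to the pair of diagonal coordinate axes of $\VV$.
So $\nu(w_\pm)\ne0$, and $\g_{w_+}$ is the subalgebra of type $E_6$ generated by the root spaces orthogonal to $\varpi$.

The vectors $w_\pm$ are eigenvectors for $\AI$, and their characters $\chi$ have order $4$ and satisfy $2\chi=d$.
The twist of the line $kw_+$ by an $\AI$-torsor is therefore spanned by a vector $v$ whose norm has square class $d$.
Over the corresponding algebra $\Delta$ the torsor reduces to $S[2]\subset S$, so $V_\Delta$ is split and $\tau(v)=0$.

The root lattice of $E_6$ modulo $2$ maps isomorphically onto $U$.
Its $36$ pairs of opposite roots give exactly the vectors on which the quadratic form $\mathbf q(u)=\frac12(u,u)\bmod2$ takes the value $1$ \cite[Ch.~VI, \S4, Exercises]{Bou}.
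The Cartan subalgebra has even dimension, so \eqref{eq:twist} gives
\[ \kappa(v)=\pf d\sum_{u\in U}\mathbf q(u)\qf u . \]
If $\mu$ is the product of $j$ distinct coordinate functions on $U$, then $\sum_u\mu(u)\qf u$ is similar to the Pfister form on the remaining $6-j$ basis vectors.
In coordinates for our symplectic basis, the function $\mathbf q$ is $x_1x_1'+x_2x_2'+x_3x_3'$ plus a linear function.
Hence $\kappa(v)\in I^5$ and $e_5(\kappa(v))=d\omega_2$.

We return to arbitrary triple systems.
The class $\phi$ has even dimension, and $G$ has no non-zero invariants of degree $1$ or $2$, so $\phi$ takes values in $I^3/I^6$.
By Theorem~\ref{th:known}(i), we have $e_3\circ\phi=\varepsilon f_3$ for some $\varepsilon\in\{0,1\}$.

The invariant $e_4\circ(\phi+\varepsilon\pi_3)$ vanishes on $\AI$.
On $\AII$ it is a multiple of $\chi_0\chi_1\chi_2\chi_3$, and by \eqref{eq:scale} it does not change when $(\lambda)$ is added to $\chi_0$.
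So it vanishes there as well, and it is zero by Theorem~\ref{th:detect}.
Since $\pi_3$ vanishes on $\AI$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Theorems~\ref{th:killing} and~\ref{th:45} provide non-zero invariants of degree $3,4,5,7$.
By Theorem~\ref{th:known}(i) and Lemma~\ref{le:bound}, there are no others.
The entries of the table that we have not computed are forced by Lemma~\ref{le:bound} and Theorem~\ref{th:detect}.
This proves (i).

For (ii), let $\alpha\in\Inv^n(G,\Q/\Z)$ with $n\ge4$.
Every Albert algebra is split by an extension of degree dividing $6$, so $12\alpha=0$ by Theorem~\ref{th:reduce}.
The $3$-primary part of $\alpha$ is zero by Theorem~\ref{th:known}(i), so $2\alpha\in\Inv^n(G)$.
Over an extension of degree at most $2$, a torsor under $\AI$ or $\AII$ reduces to $S$ or to $(\Z/4)^3$.
It is then defined over a field of transcendence degree at most $3$, where $\alpha$ vanishes.
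By restriction and corestriction, $2\alpha$ vanishes on $\AI$ and $\AII$.
So $2\alpha=0$, and $\alpha\in\Inv^n(G)$.

For (iii), note that $n$ and $\pi_3$ represent $1$, and that $\Tr_*\qf\delta$ is hyperbolic.
So $\sigma+\pi_3$ and $\theta+\pi_3$ are represented by forms of dimension $14+8<24$ and $133+7<192$, respectively.
By Theorem~\ref{th:pfister}(ii), the values of $f_4$ and $f_7$ are symbols.
Finally, $\theta+\pi_3+\pi_7$ is a Witt invariant that vanishes on $\AI$ and $\AII$, so it is zero by Corollary~\ref{co:witt}.
\end{proof}

\section{Triple systems with the same invariants}\label{se:same}

\begin{theorem}\label{th:same}
There exist a field $F\supset k$ and triple systems $V_1,V_2,\dots$ over $F$ such that
\begin{compactenum}[\rm (i)]
\item each invariant of $G$ with coefficients in $\Q/\Z$, and in particular the Rost invariant, takes the same value on all $V_m$;
\item the groups $\Aut(V_m)$ are pairwise non-isomorphic, and they remain so over every extension of $F$ of odd degree.
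\end{compactenum}
\end{theorem}

By Theorem~\ref{th:main}(iii), these groups also have isometric Killing forms.

\subsection{Triple systems from three quaternion algebras}

Write $\AI=A_0\times\qf\iota$ with $A_0\subset S[2]$, so that $U$ is the character group of $A_0$.
The centralizer of $\iota$ in $G$ is the well-known subgroup $\SL_8/\mu_2$.
The two eigenspaces of $\iota$ in $\VV$ are $\Lambda^2k^8$ and its dual.
On each of them, $\nu$ is an invariant quartic form, and it is non-zero since $\nu(w_\pm)\ne0$.
So it is a non-zero multiple of the Pfaffian.

Fix an $A_0$-torsor over a field $K$, with $u_i=(a_i)$ and $u_i'=(x_i)$.
It gives a triple system $V_+\oplus V_-$, where $V_\pm$ are the twisted eigenspaces.
It also gives a central simple algebra $B$ of degree $8$, and
\[ B\cong(a_1,x_1)\otimes(a_2,x_2)\otimes(a_3,x_3). \]
Indeed, each non-zero $u\in U$ occurs exactly once in the fixed space $\mathfrak{sl}_8$ of $\iota$.
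So $M_8(k)$ has a basis of eigenvectors $b_u$, $u\in U$.
The trace form pairs $b_u$ only with itself, so we may assume that $b_u^2=1$.
The commutation signs of the $b_u$ define a non-zero alternating form on $U$.
This form is preserved by the lifts of $\Sp(U)$ in the proof of Lemma~\ref{le:bound}, so it is the given symplectic form.
Twisting now yields the displayed decomposition.

\begin{lemma}\label{le:pfaff}
The quartic spaces $(V_+,\nu)$ and $(V_-,\nu)$ are isometric, and they are anisotropic if $B$ is a division algebra.
The multiplier of every similarity of $(V_+,\nu)$ lies in $K^{*4}\Nrd(B^*)$.
\end{lemma}
\begin{proof}
An element of $S(k)$ with square $z$ commutes with $A_0$ and conjugates $\iota$ to $\iota^{-1}$.
It gives the required isometry.
A non-zero alternating tensor with Pfaffian zero is supported on a proper non-zero subspace, so an isotropic vector of $V_+$ defines a proper non-zero one-sided ideal of $B$.

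The similarity group of the Pfaffian on $\Lambda^2k^8$ is $\GL_8/\mu_2$, and the multiplier is the determinant \cite{BGL}.
Since $B^*\to\PGL_1(B)(K)$ is onto, a similarity of $V_+$ is the product of a scalar and an element of $B^*$.
\end{proof}

Let $F\supseteq K$ and $s\in F^*$, and let $\epsilon^4=s$.
Twisting further by the class of $s$ in $H^1(F,\qf\iota)=F^*/F^{*4}$ gives, after naming the eigenspaces suitably,
\[ V(s)=\epsilon^{-1}(V_+\otimes F)\oplus\epsilon\,(V_-\otimes F). \]
This triple system comes from an $\AI$-torsor with $d=(s)$.

\begin{lemma}\label{le:val}
Assume that $B$ is a division algebra.
Let $F=K(\!(t)\!)$, let $s\in F^*$ have odd valuation, and let $c\in K^*$.
If $\Aut(V(s))\cong\Aut(V(cs))$, then $c\in K^{*2}\Nrd(B^*)$.
\end{lemma}
\begin{proof}
Let $s$ have leading term $s_0t^e$.
For $x=\epsilon^{-1}x_++\epsilon x_-\neq0$, put
\[ |x|=\min\bigl(\val(x_+)-e/4,\ \val(x_-)+e/4\bigr). \]
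Since $e$ is odd, the minimum is attained by exactly one of the two summands.
Let $\bar x_\pm\in V_\pm$ be the leading coefficient of the corresponding vector $x_\pm$.
By Lemma~\ref{le:pfaff}, $\nu(\bar x_\pm)\ne0$.
So $\nu(x)$ has valuation $4|x|$ and leading coefficient $s_0^{\mp1}\nu(\bar x_\pm)$.
The same holds in $V(cs)$, with $cs_0$ in place of $s_0$.

By assumption there are a linear bijection $g\colon V(s)\to V(cs)$ and a $\lambda\in F^*$ with $\nu(gx)=\lambda^2\nu(x)$.
Then $|gx|=|x|+\val(\lambda)/2$, so $g$ induces $K$-linear bijections between the successive quotients of the two filtrations.
The quotient of $V(s)$ in degree $-e/4$ is $V_+$.
We obtain a bijection $\bar g$ from $V_+$ to one of the spaces $V_\pm$, such that
\[ (cs_0)^{\mp1}\nu(\bar gx)=\lambda_0^2s_0^{-1}\nu(x), \]
where $\lambda_0$ is the leading coefficient of $\lambda$.
In both cases $\bar g$ is a similarity with multiplier in $cK^{*2}$.
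Lemma~\ref{le:pfaff} gives the result.
\end{proof}

\subsection{Norms from triquadratic extensions}

Elements with the following property occur in \cite{STW}.
We include a proof, because we need infinitely many of them over a field containing $k$.

\begin{lemma}\label{le:norm}
Let $M=K_0(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})$ have degree $8$ over $K_0$, and let $N_i$ be the norm of $K_0(\sqrt{a_i})/K_0$.
Let $K$ be the function field of the torus
\[ \mathcal T\colon\quad N_1(z_1)=N_2(z_2)=N_3(z_3)=c\neq0 . \]
Then $c\notin K_0^*\,K^{*2}\,N_{KM/K}(KM^*)$.
\end{lemma}
\begin{proof}
Let $\Gamma\cong\FF^3$ be the Galois group of $M/K_0$, and let $\ell_i\colon\Gamma\to\FF$ be the character of $\sqrt{a_i}$.
Over $M$ the torus splits, so there is an exact sequence of $\Gamma$-modules
\[ 0\to L\to KM^*/M^*\to\Div(\mathcal T_M)\to0 . \]
Here $L$ is the character lattice, with basis $c,z_1,z_2,z_3$.
The group of divisors is a direct sum of modules $\Z[\Gamma/\Gamma']$ for various subgroups $\Gamma'$.

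Let $P$ be the module of functions $\Gamma\to\FF$ with sum zero, where $\Gamma$ acts by translation.
These are the polynomial functions of degree at most $2$.
Setting $f(c)=1$ and $f(z_i)=\ell_i$ defines an equivariant map $f\colon L\to P$.
We claim that $H^1(\Gamma',L)\to H^1(\Gamma',P)$ is zero for every subgroup $\Gamma'\ne1$.

The exact sequence $0\to P\to\FF[\Gamma]\to\FF\to0$ identifies $H^1(\Gamma',P)$ with $\FF$, compatibly with restriction to non-trivial subgroups.
So we may assume that $\Gamma'=\qf\gamma$ has order $2$.
A cocycle is then an $x\in L$ with $x+\gamma x=0$, and $f(x)$ is a $\gamma$-invariant function of degree at most $1$.
Choose a linear form $\ell$ with $\ell(\gamma)=1$.
Then $f(x)=(1+\gamma)(\ell f(x))$ with $\ell f(x)\in P$, which proves the claim.

By Shapiro's lemma, $f$ sends the class of our extension to zero in $\Ext^1_\Gamma(\Div(\mathcal T_M),P)$.
So $f$ extends to an equivariant map $KM^*/M^*\to P$.
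This map kills constants and squares.
It also kills norms, because $\sum_{\gamma\in\Gamma}\gamma$ annihilates $P$.
Since $f(c)=1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:same}]
Let $K_0=k(a_1,a_2,a_3)$ be purely transcendental, and let $M$ and $\mathcal T$ be as in Lemma~\ref{le:norm}.
Let $K_1$ be the union of the function fields of the powers $\mathcal T^m$, and let $c_m$ be the function $c$ on the $m$-th factor.
Then $(c_m,a_i)=0$ for all $m$ and $i$.
Put $\mathcal N=N_{K_1M/K_1}(K_1M^*)$.
Lemma~\ref{le:norm}, applied over the field generated by all factors but the $m$-th, shows that
\begin{equation}\label{eq:cc}
c_mc_{m'}\notin K_1^{*2}\mathcal N\qquad(m\ne m').
\end{equation}

Let $K=K_1(\!(x_1)\!)(\!(x_2)\!)(\!(x_3)\!)$.
The algebra $B$ is generated over $KM$ by commuting elements $j_1,j_2,j_3$ with $j_i^2=x_i$.
The eight products of distinct $j_i$ form a basis over $KM$, and their values are distinct modulo the value group of $KM$.
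So $B$ is a valued division algebra.
Each of its non-zero elements is the product of an element of $K_1M^*$, a monomial in the $j_i^{\pm1}$, and a unit with residue $1$.
The last two factors have reduced norms in $K^{*2}$.
Hence $\Nrd(B^*)\subseteq K^{*2}\mathcal N$.
As $K_1^*\cap K^{*2}=K_1^{*2}$, it follows from \eqref{eq:cc} that
\begin{equation}\label{eq:nrd}
c_mc_{m'}\notin K^{*2}\Nrd(B^*)\qquad(m\ne m').
\end{equation}

Put $F=K(\!(t)\!)$ and $V_m=V(c_mt)$.
An invariant of positive degree with coefficients in $\Q/\Z$ is killed by $2$ on $\AI$, since the induced $G$-torsors are split by quadratic extensions.
The argument of Lemma~\ref{le:bound} therefore applies to it.
As there is no invariant of degree $1$, its restriction is a combination of $d\omega_1$, $d\omega_2$ and $d\omega_3$.
We have $(c_m)\omega_j=0$ for $j\ge1$, so $(c_mt)\omega_j=(t)\omega_j$ does not depend on $m$.
This proves (i).

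An extension of $F$ of odd degree has the form $K'(\!(t')\!)$, where $[K':K]$ is odd and $t$ has odd valuation.
The algebra $B_{K'}$ is still a division algebra.
Suppose that $\Aut(V_m)$ and $\Aut(V_{m'})$ become isomorphic over this extension.
Then $c_mc_{m'}\in K'^{*2}\Nrd(B_{K'}^*)$ by Lemma~\ref{le:val}.
The norm of $K'/K$ maps reduced norms to reduced norms, and $[K':K]$ is odd, so $c_mc_{m'}\in K^{*2}\Nrd(B^*)$.
By \eqref{eq:nrd}, $m=m'$.
\end{proof}

\begin{remark}
The argument needs three quaternion algebras.
For a biquaternion algebra $B$, the condition $(c)[B]=0$ implies $c\in K^{*2}\Nrd(B^*)$; see \cite{KLST}.
This agrees with the classification in dimension $32$ recalled in the introduction.
\end{remark}

\end{document}
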